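\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention}{Convention}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\NUE}{\operatorname{NUE}}
\newcommand{\occ}{\operatorname{occ}}

\begin{document}
\title[Hausdorff measure and unique ergodicity]{Hausdorff measure of the set of non-uniquely ergodic interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-uniquely ergodic exchanges of $d$ intervals with a given permutation of genus at least two form a set of Hausdorff dimension $d-3/2$. We prove that its Hausdorff measure in this dimension is always zero. The measure remains zero for the dimension function
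$r^{d-3/2}\exp\big(\kappa\sqrt{\log(1/r)\log\log\log(1/r)}\big)$
whenever $\kappa<\sqrt2$. This constant cannot be improved: for the permutation $(4321)$ the measure is infinite whenever $\kappa>\sqrt2$. As a consequence, on almost every translation surface the non-uniquely ergodic directions have zero $1/2$-dimensional Hausdorff measure.
\end{abstract}

\maketitle

Fix an irreducible permutation $\pi$ of $d\geq4$ letters, and let $\NUE(\pi)$ be the set of length vectors in the $(d-1)$-dimensional simplex whose interval exchange is not uniquely ergodic. Masur \cite{Masur82} and Veech \cite{Veech82} proved that this set is Lebesgue null. Masur \cite{Masur92} later showed that the non-uniquely ergodic directions on any translation surface have dimension at most $1/2$, and Athreya and Chaika \cite{AC} deduced that $\dim_H\NUE(\pi)\leq d-3/2$. Equality was proved in \cite{AC} for $\pi=(4321)$, by Chaika and Masur \cite{CM} for the hyperelliptic Rauzy classes, and recently in \cite{AllStrata} for all permutations of genus at least two.\footnote{Masur and Smillie \cite{MS} first showed that the nonergodic directions on a typical surface have positive dimension, and Cheung \cite{Cheung} found the first surfaces attaining the value $1/2$. Wei \cite{Wei} obtained this value almost everywhere in further strata. Masur's upper bound was extended to directions that diverge on average in \cite{AAEKMU}.} These results do not decide whether the Hausdorff measure of $\NUE(\pi)$ in its dimension is zero, positive and finite, or infinite. To our knowledge this has been open for every permutation of genus at least two.

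\section{Main theorems}

For $\kappa\geq0$ and small $r>0$, put
\[
\Psi(r)=\exp\sqrt{\log(1/r)\,\log\log\log(1/r)},\qquad
\psi_\kappa(r)=r^{d-3/2}\,\Psi(r)^\kappa .
\]
We write $\HH^\psi$ for the Hausdorff measure with dimension function $\psi$, and $\HH^s$ when $\psi(r)=r^s$.

\begin{theorem}\label{thmzero}
For every irreducible permutation $\pi$ of $d\geq4$ letters and every $\kappa<\sqrt2$,
\[
\HH^{\psi_\kappa}(\NUE(\pi))=0.
\]
In particular, $\HH^{d-3/2}(\NUE(\pi))=0$.
\end{theorem}

For typical surfaces this settles the endpoint of Masur's bound. The passage from interval exchanges to surfaces follows \cite{MW} and \cite[Section 6]{AC}.

\begin{corollary}\label{corsurfaces}
Let $\kappa<\sqrt2$ and $\varphi(r)=r^{1/2}\Psi(r)^\kappa$. In every stratum of translation surfaces of genus at least two, the non-uniquely ergodic directions of Masur--Veech almost every surface form an $\HH^\varphi$-null set. In particular they form an $\HH^{1/2}$-null set.
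\end{corollary}
\begin{proof}
The zippered rectangle construction attaches to $\pi$, to $x\in\R^d_{>0}$, and to $y$ in an open cone, a surface $X(\pi,x,y)$ whose vertical flow is a suspension of the exchange with lengths $x$. The pair $(x,y)$ is a system of period coordinates, and every surface without vertical or horizontal saddle connections arises in this way \cite{Veech82,Yoccoz}. The horizontal shear $h_s$ satisfies $h_sX(\pi,x,y)=X(\pi,x+sy,y)$ for small $s$.

By Theorem \ref{thmzero}, any bounded part of the cone over $\NUE(\pi)$ has covers by balls with $\sum r_i^{d-1}\varphi(r_i)$ arbitrarily small. Integrate over the lines parallel to $y$. We find that for $(x,y)$ outside a Lebesgue null set $Z_\pi$, the line $x+\R y$ meets this cone in an $\HH^\varphi$-null set.

Almost every surface $X$ has no horizontal saddle connection and satisfies $h_qX\notin X(\pi,Z_\pi)$ for all $\pi$ and all rational $q$. For such an $X$ and all but countably many $s$, we can write $h_sX=X(\pi,x,y)$. Taking $q$ close to $s$ shows that the line $x+\R y$ is not exceptional, so the non-uniquely ergodic parameters near $s$ are $\HH^\varphi$-null. Finally, $s$ is a smooth coordinate on the non-horizontal directions of $X$.
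\end{proof}

The constant in Theorem \ref{thmzero} is best possible.

\begin{theorem}\label{thminfinite}
If $\pi=(4321)$ and $\kappa>\sqrt2$, then $\HH^{\psi_\kappa}(\NUE(\pi))=\infty$.
\end{theorem}

\begin{remark*}
We do not treat $\kappa=\sqrt2$, and we do not prove that $\sqrt2$ is the threshold in other Rauzy classes. Corollary \ref{corsurfaces} is claimed only for almost every surface.
\end{remark*}

\begin{remark*}
The plan for Theorem \ref{thmzero} is as follows. A non-uniquely ergodic length vector is well approximated by a sequence of rational hyperplanes. We show that when the $j$th hyperplane appears, a second linear form must also be small, by a factor $\delta_j$ with $\sum\delta_j<\infty$ (Proposition \ref{propstructure}). We then compare the gain $\prod\delta_j$ with the number of possible sequences of scales. The summability is a combinatorial relative of the unique ergodicity criteria of Cheung--Eskin \cite{CE} and Trevi\~no \cite{Trevino}. The volume estimates are of the kind used by Boshernitzan \cite{Bosh85} and Kerckhoff \cite{Kerckhoff}.
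\end{remark*}

\section{Preliminaries and notation}

\begin{convention}
We write $A\lesssim B$ or $A=O(B)$ for an inequality up to a multiplicative constant, and $A\asymp B$ for a two-sided one. Constants depend only on $\pi$ and $\kappa$, unless a subscript indicates otherwise.
\end{convention}

\begin{convention}
Linear forms on $\R^d$ are identified with vectors, $\|\cdot\|$ is the Euclidean norm, and $|y|=\sum_a y_a$. For a word $u$ in the letters $1,\dots,d$, we denote by $|u|$ its length and by $\bar u\in\mathbb Z^d$ its vector of letter counts. Subwords are always contiguous.
\end{convention}

Let $\Delta=\{x\in\R_{>0}^d:|x|=1\}$, with normalized Lebesgue measure $\PP$. For $x\in\Delta$, cut $[0,1)$ into consecutive half-open intervals $I_1,\dots,I_d$ of lengths $x_1,\dots,x_d$. The \textsf{interval exchange} $T=T_x$ translates $I_a$ by
\[
(\Omega x)_a=\sum_{\pi(b)<\pi(a)}x_b-\sum_{b<a}x_b .
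\]
The matrix $\Omega$ is antisymmetric. Put $\tau_a=\pi(a)-a$. Irreducibility implies that all entries of $-\Omega\tau$ are positive integers. Hence
\begin{equation}\label{height}
\langle\Omega y,\tau\rangle\geq|y|\quad\text{and}\quad\|\Omega y\|\asymp|y|\qquad(y\in\R^d_{\geq0}).
\end{equation}
The \textsf{direction} of a nonzero vector $y\geq0$ is the bounded vector $\theta(y)=\Omega y/\langle\Omega y,\tau\rangle$.

Call $x$ \textsf{irrational} if its coordinates are linearly independent over $\mathbb Q$. The other points lie on countably many hyperplanes, so they form an $\HH^{\psi_\kappa}$-null set. Until the proof of Theorem \ref{thminfinite}, $x$ is irrational and all events are sets of irrational points. By Keane \cite{Keane75}, $T$ is then minimal, and no iterate $T^n$, $n\geq0$, sends an endpoint in $(0,1)$ of an interval $T(I_a)$ to an endpoint in $(0,1)$ of an interval $I_b$.

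For a word $u=u_0\cdots u_{n-1}$ let $I_u=\bigcap_iT^{-i}I_{u_i}$. This is a half-open interval on which $T,\dots,T^n$ are translations. Let $\LL=\LL(x)$ be the set of words with $I_u\neq\emptyset$, including the empty word, and let $\LL_n$ be the set of those of length $n$.

The \textsf{extension graph} $E(u)$ of $u\in\LL$ is the bipartite graph with left vertices $au\in\LL$, right vertices $ub\in\LL$, and edges $aub\in\LL$, where $a,b$ are letters. It is the intersection graph of the two partitions $\{T(I_{au})\}_a$ and $\{I_{ub}\}_b$ of $I_u$. These have no common interior endpoint, so \emph{$E(u)$ is a tree} (cf.\ \cite{Berthe}). This has two consequences. First, $\#\LL_n=(d-1)n+1\leq dn$ for $n\geq1$. Second, by removing leaves from these trees one sees that there is a unique family of linear forms $(\ell_u)_{u\in\LL}$ on $\R^d$ such that
\[
\ell_a(y)=y_a,\qquad \ell_u=\sum_a\ell_{au}=\sum_b\ell_{ub}.
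\]
The form $\ell_u$ has integer coefficients and depends only on $u$ and $\LL_{|u|}$. By uniqueness, if $\mu$ is an invariant measure and $y=(\mu(I_a))_a$, then $\ell_u(y)=\mu(I_u)$. In particular $\ell_u(x)$ is the length of $I_u$. Let
\[
P_n=P_n(x)=\{y\in\R^d:|y|=1,\ \ell_u(y)\geq0\text{ for all }u\in\LL_n\}.
\]
This polytope has $x$ in its relative interior, and it decreases with $n$.

\begin{lemma}\label{lemcells}
An irrational point $x'$ satisfies $\LL_n(x')=\LL_n(x)$ if and only if $x'\in P_n(x)$.
\end{lemma}
\begin{proof}
Equal languages give equal forms, which proves one implication. Conversely, let $x'\in P_n(x)$. Suppose that the languages agree up to length $k+1<n$, and let $u\in\LL_k$. Order the edges $aub$ of $E(u)$ by the position of $T(I_{aub})$ in $I_u$. Along this order both $\pi(a)$ and $b$ are nondecreasing. Cut $I_u(x')$, in the same order, into intervals of lengths $\ell_{aub}(x')$, which are positive because $x'$ is irrational. Grouping these intervals by $a$ and by $b$ gives the two partitions of $I_u(x')$ described above, since the orders and lengths are correct. So the extension graphs agree, and the languages agree at length $k+2$.
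\end{proof}

Thus the polytopes $P_n$ are the atoms of a filtration $(\FF_n)$.

The \textsf{Rauzy graph} $G_n$ has vertex set $\LL_{n-1}$ and edge set $\LL_n$, each word leading from its prefix to its suffix. It is strongly connected. The map $y\mapsto(\ell_u(y))_{u\in\LL_n}$ identifies $\R^d$ with the space of circulations on $G_n$. A \textsf{cycle} of $G_n$ will mean a simple directed cycle, identified with the vector $c\in\mathbb Z_{\geq0}^d$ such that $\ell_u(c)=1$ on its edges and $\ell_u(c)=0$ on the other edges. Its length is $|c|\leq dn$. Nonnegative circulations decompose into cycles, so every vertex of $P_n$ has the form $c/|c|$. A cycle spells a periodic word, and for $|u|\leq n$ the number of occurrences of $u$ per period is $\ell_u(c)$.

We need three facts about invariant probability measures. The first goes back to Katok \cite{Katok}.

\begin{lemma}\label{lemkatok}
If $\mu'$ is an invariant probability measure other than Lebesgue measure and $x'=(\mu'(I_a))_a$, then $\theta(x')\neq\theta(x)$.
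\end{lemma}
\begin{proof}
Suppose that $\Omega x'=t\,\Omega x$. Then $z\mapsto\mu'([0,z))-tz$ is $T$-invariant. It is continuous because $\mu'$ has no atoms, so it is constant by minimality. Hence $\mu'$ is Lebesgue measure.
\end{proof}

The second is Boshernitzan's criterion, applied to the minimal subshift with language $\LL$.

\begin{theorem}[\cite{Bosh92}]\label{thmbosh}
If $T$ is not uniquely ergodic, then every invariant probability measure $\mu$ satisfies $n\min_{u\in\LL_n}\mu(I_u)\to0$.
\end{theorem}

For the third, let $A_p:[0,1)\to\R^d$ equal $\bar u/p$ on $I_u$ for $u\in\LL_p$, and put
\[
\varepsilon_p=\varepsilon_p(\mu)=\|A_p-A_p\circ T^p\|^2_{L^2(\mu)} .
\]
Since $A_{2p}=\frac12(A_p+A_p\circ T^p)$, the parallelogram law gives $\varepsilon_p=4\|A_p\|_{L^2(\mu)}^2-4\|A_{2p}\|_{L^2(\mu)}^2$. Therefore
\begin{equation}\label{energy}
\sum_{k\geq0}\varepsilon_{2^k}\leq4 .
\end{equation}

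\section{Results for irrational interval exchanges}

We say that a linear form is \textsf{alive} at time $n$ if it equals $\ell_u$ for some $u\in\LL_n$. A word $v=aub\in\LL$ is a \textsf{connection} if $\ell_v\neq\ell_{au}$ and $\ell_v\neq\ell_{ub}$. Equivalently, neither end of the edge $v$ of $E(u)$ is a leaf.

\begin{lemma}\label{lemforms}
There is a constant $\Lambda\geq1$ with the following properties.
\begin{itemize}
\item[(i)] If $v$ is a connection and $w=\ell_v$, then $w=\pm\Omega\bar v+O(1)$ and $\Lambda^{-1}\|w\|\leq|v|\leq\Lambda\|w\|$.
\item[(ii)] If $w$ is alive at time $m$, then $\|w\|\leq\Lambda m$, and $w$ is alive at all times in $[\Lambda\|w\|,m]$. If moreover $m\geq2\Lambda\|w\|$, then $w\leq4/m$ on $P_m$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Neither of the intervals $T(I_{au})$ and $I_{ub}$ contains the other. So one endpoint of their intersection is an endpoint $\alpha$ of $T(I_a)$, and the other is $\beta-\langle\bar u,\Omega x\rangle$ for an endpoint $\beta$ of $I_b$. Thus $w(x)=\pm(\langle\bar u,\Omega x\rangle+\alpha-\beta)$. As $x$ is irrational, this is an identity between integer forms. Now use \eqref{height} and $\|w\|\geq1$.

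(ii) Let $w=\ell_V$ with $|V|=m$, and let $v$ be a shortest subword of $V$ with $\ell_v=w$. It is a letter or a connection, so $\Lambda^{-1}\|w\|\leq|v|\leq\Lambda\|w\|$. The form of every subword between $v$ and $V$ has the value $w(x)$ at $x$, and therefore equals $w$. This proves the first two claims.

If $m\geq2\Lambda\|w\|$, then $V=v_-vv_+$ with $\max(|v_-|,|v_+|)\geq m/4$. Every occurrence of $v$ in an orbit extends to $V$, since $I_v$ and $I_V$ have equal lengths. Suppose that a point of $I_v$ returns to $I_v$ after $k\leq m/4$ steps. Then $V$ contains a second copy of $v$ at distance $k$ from the first. So $T^k$ or $T^{-k}$ translates $I_v$ into itself, contradicting minimality. Hence $w(x)\leq4/m$. By Lemma \ref{lemcells} the same holds at all irrational points of $P_m$, and so on all of $P_m$.
\end{proof}

\begin{lemma}\label{lemvolume}
Let $\alpha,\beta>0$.
\begin{itemize}
\item[(i)] Given $\FF_n$, the probability that some form $w$ alive at time $n$ has $w(x)\leq\alpha/n$ is $O(\alpha)$. The probability that two distinct such forms have $w(x)\leq\alpha/n$ and $w'(x)\leq\beta/n$ is $O(\alpha\beta)$.
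\item[(ii)] Let $Y\in\FF_n$ and $\alpha\leq1$. The part of $Y$ where the first event in \textup{(i)} occurs can be covered by $O(\alpha\PP(Y)r^{1-d})$ balls of radius $r=\alpha/n^2$. The whole of $Y$ can be covered by $O(\PP(Y)r^{1-d})$ balls of radius $r=1/n^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Triangulate each $P_n$ without adding vertices. It is enough to work in one simplex $\Sigma$, with vertices $c_i/|c_i|$ and barycentric coordinates $t_i$, $1\leq i\leq d$. An alive form takes the values $0,1$ on the basis $(c_i)$, so there are at most $2^d$ such forms. Moreover $w(x)\geq t_i/(dn)$ whenever $w(c_i)=1$. Every alive form has such an index, and for two distinct forms the indices can be chosen distinct. Since $(t_i)$ is uniformly distributed on the standard simplex, (i) follows.

For (ii), choose $d$ independent alive forms. Their values on the $c_i$ make an invertible matrix of zeros and ones, whose inverse is $O(1)$. By Lemma \ref{lemforms}, the vectors of the basis dual to $(c_i)$ have norm $O(n)$. Thus each $t_i$ is $O(n^2)$-Lipschitz. The $r$-neighborhood of $\Sigma\cap\{t_i\leq d\alpha\}$ in the hyperplane $|y|=1$ is therefore contained in a set
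\[
\{t_i\leq C\alpha,\ \ t_k\geq-C\alpha\text{ for all }k\},
\]
whose volume is $O(\alpha\operatorname{vol}\Sigma)$. A maximal $r$-separated subset gives the cover. The same argument with $\alpha=1$ covers all of $\Sigma$.
\end{proof}

For a cycle $c$ of $G_N$, let $\LL^c=\{u\in\LL:|u|\leq N,\ \ell_u(c)>0\}$. A word of $\LL\setminus\LL^c$ of length at most $N$ is an \textsf{exit} if deleting its last letter gives a word of $\LL^c$, and an \textsf{entrance} if deleting its first letter does. Let $\BB_m(c)$ be the set of forms of the exits and entrances of length $m$. These forms are alive at time $m$ and vanish at $c$.

\begin{lemma}\label{lemboundary}
Let $c$ be a cycle of $G_N$.
\begin{itemize}
\item[(i)] There are at most $5d$ exits of each length, and $\BB_m(c)\neq\BB_{m+1}(c)$ for at most $5d$ values of $m<N$.
\item[(ii)] Suppose that $\BB_m(c)=\{w\}$ and $\Lambda\|w\|\leq n\leq m$. Then all exits of length $n$ have form $w$. Moreover, a word of $\LL$ with length in $[n,m]$ belongs to $\LL^c$ as soon as all its subwords of length $n$ do.
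\end{itemize}
\end{lemma}
\begin{proof}
(i) For $u\in\LL^c_{m-1}$, let $E^c(u)$ be the subforest of $E(u)$ formed by the vertices and edges in $\LL^c$. It is nonempty and has no isolated vertices. Let $k(u)$ be its number of components, $o(u)$ the number of vertices outside it, and $e_i(u)$ the number of edges outside it having exactly $i$ ends in it. Contracting the components leaves a tree, so
\[
e_0+e_1+e_2=k+o-1,\qquad e_2\leq k-1 .
\]
Let $B_m$ be the number of exits plus the number of entrances of length $m$, and let $s_m=\#\LL^c_m-\#\LL^c_{m-1}\geq0$. Summing over $u$, we have
\[
B_m=\sum o,\qquad B_{m+1}=\sum(e_1+2e_2),\qquad s_{m+1}-s_m=\sum(1-k).
\]
Consequently
\[
(B_{m+1}+3s_{m+1})-(B_m+3s_m)\leq-\sum(k-1+e_0).
\]
As $B_1+3s_1\leq5d$, we get $B_m\leq5d$. Also, for all but $5d$ values of $m$, every $u$ has $k=1$ and $e_0=0$. In that case the edges outside $E^c(u)$ join $E^c(u)$ to leaves, and these leaves are all the outside vertices. A leaf has the same form as its edge, so $\BB_{m+1}(c)=\BB_m(c)$.

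(ii) Let $n\leq j<m$, and suppose by downward induction that $\BB_{j+1}(c)\subset\{w\}$. Let $u\in\LL^c_{j-1}$. An edge outside $E^c(u)$ with an end in $E^c(u)$ has form $w$, and is too long to be a connection by Lemma \ref{lemforms}. So one of its ends is a leaf. This leaf is outside $E^c(u)$, which has no isolated vertices. Since $E(u)$ is connected, all outside vertices are such leaves, and $\BB_j(c)\subset\{w\}$.

We have also shown that no outside edge has both ends in $E^c(u)$. In other words, if $aub\in\LL_{j+1}$ and $au,ub\in\LL^c$, then $aub\in\LL^c$. Upward induction on $j$ gives the last claim.
\end{proof}

Put $D=10d+1$, let $S$ be a large power of $2$, and let $R=S^D$. The $k$th \textsf{block} is the interval of integers $[R^k,R^{k+1}]$, and its \textsf{parts} are the $D$ intervals $[S^iR^k,S^{i+1}R^k]$. A block is \textsf{covered} if it can be partitioned into at most $D$ intervals, on each of which some form is alive throughout. It is \textsf{doubled} if two distinct forms are alive throughout one of its parts. Let $\DD_k\in\FF_{R^{k+1}}$ be the event that the $k$th block is covered and doubled.

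\begin{lemma}\label{lemdouble}
If $S$ is large enough, then $\PP(\DD_k\mid\FF_{R^k})\leq1/(2R)$ for all $k$.
\end{lemma}
\begin{proof}
If $w$ is alive at times $n$ and $m\geq2\Lambda^2n$, then $w(x)\leq4/m$ by Lemma \ref{lemforms}. So for any $n\leq m$, given $\FF_n$, the event that some form is alive throughout $[n,m]$ has probability $O(n/m)$. For two distinct forms the probability is $O((n/m)^2)$. Both events belong to $\FF_m$.

Suppose that $\DD_k$ occurs. Cut out of the block the doubled part, and the at most $D-1$ dyadic intervals $[2^i,2^{i+1}]$ containing a break of the partition. What remains consists of at most $D+1$ intervals with dyadic endpoints, on each of which some form is alive throughout. There are $O((\log S)^D)$ such configurations. By successive conditioning each has probability $O(R^{-1}S^{-1})$, with constants independent of $S$.
\end{proof}

Fix such an $S$, with $R\geq\max(4,\Lambda^2)$. From now on $R$ is a constant. For $n<N$ and $\delta>0$, let $\EE(n,N,\delta)$ be the event that there are distinct forms $w,w'$, alive at time $n$, such that
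\[
w\leq4R/N\quad\text{and}\quad w'\leq\delta/n\quad\text{on all of }P_N(x).
\]
Because the inequalities are required on the whole atom, this event belongs to $\FF_N$. By Lemma \ref{lemvolume},
\begin{equation}\label{Ebound}
\PP(\EE(n,N,\delta)\mid\FF_n)\lesssim\delta n/N .
\end{equation}

Given an invariant probability measure $\mu$ and $0<\gamma<1$, call a cycle $c$ of $G_N$ \textsf{heavy} if $\mu(I_u)\geq\gamma\,\ell_u(c)/|c|$ for all $u\in\LL$ with $|u|\leq N$. The next lemma produces the second small form.

\begin{lemma}\label{lemsecond}
Let $c$ be a heavy cycle of $G_N$. Suppose that $\BB_m(c)=\{w\}$ for some $m\in[N/R,N]$, and that
\[
\big\|\theta(c)-w/\langle w,\tau\rangle\big\|\geq\gamma/2 .
\]
Let $n$ be the least power of $R$ with $n\geq\Lambda\|w\|$. If $\|w\|$ is large enough in terms of $x,\mu,\gamma$, then $N\geq R^2n$ and $x\in\EE(n,N,\delta)$, where $\delta\lesssim_\gamma\varepsilon_p$ for a power of two $p\asymp_\gamma n$.
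\end{lemma}
\begin{proof}
\emph{Step 1: $\LL^c$ contains a word with a different direction.}
The set $\LL^c_m$ is a proper subset of $\LL_m$ and $G_m$ is strongly connected, so there is an exit of length $m$. A shortest subword $v$ of this exit with $\ell_v=w$ is a connection, and $|v|\asymp n$. Since $w(c)=0$, the word $v$ is a suffix of the exit. So deleting its last letter gives a word $v'\in\LL^c$. By Lemma \ref{lemforms} and \eqref{height},
\[
\theta(\bar v')=w/\langle w,\tau\rangle+O(1/\|w\|).
\]
Choose a unit vector $\xi$ with $\langle\xi,\theta(\bar v')-\theta(c)\rangle\geq\gamma/3$, and set
\[
\phi(y)=\langle\xi,\Omega y\rangle-\langle\xi,\theta(c)\rangle\langle\Omega y,\tau\rangle .
\]
Then $\|\phi\|\lesssim1$, $\phi(c)=0$, and $\phi(\bar v')\geq\gamma|v'|/3$. We regard $\phi$ as a function on letters. Let $p$ be a power of two comparable to a sufficiently small constant times $\gamma|v'|$. Cutting $v'$ into pieces of length $p$ and a short remainder, we find a piece on which $\phi$ has average at least $\gamma/4$.

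\emph{Step 2: $\LL^c$ contains a rare word.}
For $u\in\LL^c_{2p}$, let $F(u)$ and $F^+(u)$ be the averages of $\phi$ on the first and second halves of $u$, and let $\eta=\max|F^+-F|$. By Step 1 we have $F\geq\gamma/4$ somewhere, and since $\phi(c)=0$ we have $F\leq0$ somewhere.

The graph with vertices $\LL^c_{2p}$ and edges $\LL^c_{2p+1}$ is strongly connected and has at most $2dp$ vertices. So it contains an infinite path $u_0,u_1,\dots$ with $F(u_0)\geq\gamma/4$ and $F(u_l)\leq0$ for some $l\leq2dp$. Note that $F(u_{i+p})=F^+(u_i)$. Thus in the word spelled by the path, the average of $\phi$ over $Jp$ letters starting at position $i$ is $F(u_i)+O(J\eta)$. The averages for $i=0$ and $i=l$ differ by $O(1/J)$. Hence $\gamma\lesssim J\eta+1/J$ for every integer $J\geq1$, and $\eta\gtrsim\gamma^2$.

Along the periodic word spelled by $c$, the function $F^+-F$ has mean zero, changes by $O(1/p)$ at each step, and attains the modulus $\eta$. It therefore takes $\gtrsim\eta p$ distinct values of modulus at least $\eta/2$. These come from distinct words $u\in\LL^c_{2p}$, each contributing $\gtrsim\eta^2\mu(I_u)$ to $\varepsilon_p$. So one of them has $\mu(I_u)\lesssim_\gamma\varepsilon_p/n$. As $c$ is heavy,
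\begin{equation}\label{rare}
\frac1{dN}\leq\frac{\ell_u(c)}{|c|}\lesssim_\gamma\frac{\varepsilon_p}{n}.
\end{equation}
By \eqref{energy}, $\varepsilon_p$ is small when $\|w\|$ is large. Thus $N\geq R^2n$, and so $m\geq2n$. Extend $u$ to a word $e\in\LL^c_n$. Then $e$ also satisfies \eqref{rare}, and $\ell_e\neq w$ because $\ell_e(c)>0=w(c)$.

\emph{Step 3: $e$ is rare throughout $P_N$.}
By Lemma \ref{lemforms}, $w$ is alive at time $n$, and $w\leq4/m\leq4R/N$ on $P_N$. Write $\occ_e(g)$ for the number of occurrences of $e$ in a word $g$. Every word of $\LL^c$ contains $e$ at most
\[
M=\ell_e(c)\Big(\frac N{|c|}+1\Big)\lesssim N\,\frac{\ell_e(c)}{|c|}
\]
times.

In a word $g\in\LL_m$, consider the maximal runs of consecutive subwords of length $n$ that lie in $\LL^c$. By Lemma \ref{lemboundary}(ii), each run spells a word of $\LL^c$. Each run, except possibly the last, is followed by an exit of length $n$. Hence
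\[
\occ_e(g)\leq M\Big(1+\sum_{v}\occ_v(g)\Big),
\]
where $v$ now ranges over the exits of length $n$. There are at most $5d$ of them, and all have form $w$. For $y\in P_N$, multiply by $\ell_g(y)/(m-n+1)$ and sum over $g$. This gives
\[
\ell_e(y)\leq M\Big(\frac2m+5d\,w(y)\Big)\lesssim\frac{\ell_e(c)}{|c|}\lesssim_\gamma\frac{\varepsilon_p}n .\qedhere
\]
\end{proof}

\begin{proposition}\label{propstructure}
Let $x\in\NUE(\pi)$ be irrational. Then either $x\in\DD_k$ for all large $k$, or there are integers $0\leq b_1<f_1\leq b_2<f_2\leq\cdots$ with $f_j\geq b_j+2$, and numbers $\delta_j>0$ with $\sum_j\delta_j<\infty$, such that for every $j$,
\begin{equation}\label{pattern}
x\in\EE(R^{b_j},R^{f_j},\delta_j),\qquad x\in\DD_k\ \text{ for }f_j\leq k\leq b_{j+1}-3 .
\end{equation}
\end{proposition}
\begin{proof}
Take $\mu'$ and $x'$ as in Lemma \ref{lemkatok}, and let $\mu$ be the average of $\mu'$ and Lebesgue measure. For every $N$, each of $x,x'$ is a convex combination of $d$ vertices $c/|c|$ of $P_N$. A cycle with coefficient at least $2\gamma$ is heavy. So by \eqref{height}, both $\theta(x)$ and $\theta(x')$ lie within $O(\gamma)$ of the convex hull of the directions of the heavy cycles. Since $\theta(x)\neq\theta(x')$, we can fix $\gamma$ such that every $G_N$ has heavy cycles $c,c'$ with $\|\theta(c)-\theta(c')\|\geq\gamma$.

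For the $k$th block, choose such a pair with $N=R^{k+1}$. Let $m$ lie in the block. If $\BB_m(c)$ were empty, then $\LL^c_m=\LL_m$ by strong connectivity, and $\mu(I_u)\geq\gamma/(dRm)$ for all $u\in\LL_m$. Theorem \ref{thmbosh} excludes this for large $k$, and likewise for $c'$. We consider only such $k$.

By Lemma \ref{lemboundary}, the set $\BB_m(c)\cup\BB_m(c')$ changes at most $D-1$ times. So the block is covered, and this set is constant on one of its parts. If the block is not doubled, then on that part $\BB_m(c)=\BB_m(c')=\{w\}$ for a single form $w$. We fix one such $w$ and say that it \textsf{leads} the block. When $\|w\|$ is large, one of $c,c'$ satisfies the hypotheses of Lemma \ref{lemsecond}.

Suppose that infinitely many blocks are not doubled. A form $w$ can lead only finitely many blocks, by Lemma \ref{lemforms}(ii) and $w(x)>0$. Starting from a leader $w_1$, let $f_j-1$ be the index of the last block led by $w_j$, and let $w_{j+1}$ lead the next block that is not doubled. The $w_j$ are distinct integer forms, so $\|w_j\|\to\infty$. Let $b_j$ be least with $R^{b_j}\geq\Lambda\|w_j\|$. After discarding finitely many terms, Lemma \ref{lemsecond} gives $f_j\geq b_j+2$ and the first half of \eqref{pattern}, with $\delta_j\lesssim_\gamma\varepsilon_{p_j}$ and $p_j\asymp_\gamma R^{b_j}$.

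If $b_{j+1}<f_j$, then $w_{j+1}$ would be alive throughout block $f_j-1$, which would be doubled. Hence $b_{j+1}\geq f_j$. If $w_{j+1}$ leads block $k$, then
\[
R^{b_{j+1}-1}<\Lambda\|w_{j+1}\|\leq\Lambda^2R^{k+1}\leq R^{k+2},
\]
so $k\geq b_{j+1}-2$. This gives the second half of \eqref{pattern}. Finally, each power of two occurs boundedly often among the $p_j$, so $\sum\delta_j<\infty$ by \eqref{energy}.
\end{proof}

\section{Proofs of main theorems}

Throughout this section, $\lambda_j=\log\log j$.

\begin{proof}[Proof of Theorem \ref{thmzero}]
The \textsf{cost} of a family of balls is the sum of $\psi_\kappa$ over their radii. By Lemmas \ref{lemvolume} and \ref{lemdouble}, the set $\bigcap_{k_0\leq i<k}\DD_i$ has a cover by balls of radius $R^{-2k}$ with cost
\[
\lesssim(2R)^{k_0-k}R^k\,\Psi(R^{-2k})^\kappa .
\]
This tends to $0$ as $k\to\infty$, so the first alternative of Proposition \ref{propstructure} holds only on a null set.

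For each $x$ satisfying the second alternative, fix sequences as in \eqref{pattern}. By countable subadditivity we may fix the value of $b_1$, and we allow constants to depend on it. Put
\[
\Gamma_j=\sum_{i<j}(b_{i+1}-f_i),\qquad \sigma_j=\frac1j\sum_{i\leq j}i\delta_i .
\]
Then $\sigma_j\to0$ and $\sum_j\sigma_j/j\leq2\sum_i\delta_i<\infty$. Call $j\geq3$ \textsf{good} if $\sigma_j\leq1/\log j$, and \textsf{bad} otherwise. The sum of $1/(j\log j)$ over bad $j$ converges, so
\begin{equation}\label{bad}
\sum_{j\leq J,\ j\text{ bad}}\frac1j=o(\log J).
\end{equation}

\emph{Step 1: covers.}
Consider a tuple $(j,b,f,\Gamma,\Theta)$ with $j\geq3$ and $\Theta\in\{1,\log j\}$. Let $Z$ be the set of $x$ for which
\[
b_j=b,\qquad f_j=f,\qquad\Gamma_j=\Gamma,\qquad\sigma_j\leq1/\Theta .
\]
For $x\in Z$ and $i<j$, let $m_i=\lceil i\Theta\delta_i\rceil$. Then $\delta_i\leq m_i/(i\Theta)$ and $\sum m_i\leq2j$. So there are at most $4^j$ possible sequences $(m_i)$, and each has $\prod m_i\leq e^{2j}$.

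Fix $b_i,f_i,m_i$ for $i<j$. Consider the intersection of the events \eqref{pattern} over these $i$, with $\delta_i$ replaced by $m_i/(i\Theta)$. It belongs to $\FF_{R^b}$. The events concern consecutive, non-overlapping intervals of time. By \eqref{Ebound}, Lemma \ref{lemdouble} and successive conditioning, the intersection has probability at most
\[
C^jR^{-b}\,2^{-\Gamma}\prod_{i<j}\frac{m_i}{i\Theta}.
\]
There are at most $b^{j-1}/(j-1)!$ choices of the $b_i$. There are at most $4^j(4/3)^\Gamma$ choices of the $f_i$, because the gaps $b_{i+1}-f_i$ have sum $\Gamma$ and $\sum_{k\geq0}(3/4)^k=4$. Hence $Z$ lies in a set $Y\in\FF_{R^b}$ with
\[
\PP(Y)\leq R^{-b}\Big(\frac23\Big)^{\Gamma}\Big(\frac{Cb}{j^2\Theta}\Big)^{j-1},
\]
for a larger constant $C$.

On $Z$, some form alive at time $R^b$ is at most $4R^{1-f}$. Apply Lemma \ref{lemvolume}(ii) with $\alpha=4R^{1+b-f}\leq1$. It covers $Z$ by balls of radius $r=4R^{1-b-f}$ at cost $\lesssim\alpha\PP(Y)r^{-1/2}\Psi(r)^\kappa\lesssim W$, where
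\[
W=R^{-(f-b)/2}\Big(\frac23\Big)^{\Gamma}\Big(\frac{Cb}{j^2\Theta}\Big)^{j-1}\Psi(R^{-b-f})^\kappa .
\]
Call the tuple \textsf{cheap} if $W\leq f^{-5}$. For each $f$ there are $O(f^3)$ tuples with $Z\neq\emptyset$, so the cheap tuples have finite total cost. Therefore the points that lie in $Z$ for infinitely many cheap tuples form an $\HH^{\psi_\kappa}$-null set.

\emph{Step 2: every point has infinitely many cheap tuples.}
Suppose that some $x$ does not. Put
\[
L_j=(f_j-b_j)\log R,\qquad T_j=\sum_{i<j}L_i,
\]
\[
u_j=(b_j+f_j)\log R=2T_j+L_j+2(\Gamma_j+b_1)\log R .
\]
For all large $j$, the inequality $W>f_j^{-5}$ reads
\begin{equation}\label{notcheap}
\frac{L_j}2+\Gamma_j\log\frac32\leq\kappa\sqrt{u_j\log\log u_j}+(j-1)\log\frac{Cb_j}{j^2\Theta}+5\log f_j .
\end{equation}
It holds with $\Theta=1$, and for good $j$ also with $\Theta=\log j$.

The middle term on the right is at most $2\sqrt{Cb_j}$. So $L_j+\Gamma_j\lesssim\sqrt{u_j\log\log u_j}$, and therefore $u_j\sim2T_j$. It follows that $\sqrt{T_{j+1}}-\sqrt{T_j}\lesssim\sqrt{\log\log T_j}$. Thus $j\lesssim T_j\lesssim j^2\lambda_j$ for large $j$. In particular $\log\log u_j\sim\lambda_j$, and
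\[
z_j=\frac{T_j}{j^2\lambda_j}
\]
is bounded. Moreover $(j-1)\log(Cb_j/j^2)+5\log f_j\leq o(j\lambda_j)$.

Let $\chi_j=1$ for good $j$ and $\chi_j=0$ for bad $j$. Then \eqref{notcheap} gives
\[
\frac{L_j}{j\lambda_j}\leq2\kappa\sqrt{2z_j}-2\chi_j+o(1).
\]
Since $T_{j+1}=T_j+L_j$ and $\lambda_j$ is increasing, we obtain
\[
j(z_{j+1}-z_j)\leq2\kappa\sqrt{2z_j}-2z_j-2\chi_j+o(1)\leq\kappa^2-2\chi_j+o(1).
\]
Divide by $j$ and sum, using \eqref{bad}. The result is $z_J\leq(\kappa^2-2+o(1))\log J$. As $\kappa^2<2$ and $z_J>0$, this is a contradiction.
\end{proof}

For Theorem \ref{thminfinite} we use the Rauzy paths of Athreya and Chaika \cite{AC}, which continue the approach of Keane \cite{Keane77}. What is new is the choice of their lengths, which is random and spread over many scales. We need two standard facts about Rauzy induction \cite{Veech78,Yoccoz}.
\begin{itemize}
\item The matrix $M$ of a loop based at $\pi$, which expresses the old lengths in terms of the new ones, satisfies $M^{\mathsf T}\Omega M=\Omega$.
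\item If two distinct points of $\Delta$ have the same infinite Rauzy path, then their exchanges are not uniquely ergodic.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thminfinite}]
The notation here is independent of that in the previous proof.

\emph{Step 1: the loops.}
Let the lengths be $(x_1,x_2,x_3,x_4)$, and put $s=x_1+x_2$. After letter $4$ beats letters $1$ and $2$, the bottom row is $(4213)$ and the fourth length is $x_4'=x_4-s$. Two loops return to this vertex: either $3$ beats $4$, or $4$ beats $3,1,2$ in turn. On the pair $(x_3+s,x_4')$ they act as the two subtractions of the Euclidean algorithm. So they generate every nonnegative matrix of $SL_2(\mathbb Z)$.

After any sequence of these loops, let $4$ beat $3$, which returns us to $(4321)$. We then reverse the order of the coordinates and repeat. The reversal means that the next loop is taken in the mirror half of the Rauzy diagram.

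Write the successive length vectors as $x^{(j)}=(a_j,b_j,b_{j-1},a_{j-1})$, and let $s_j=a_j+b_j$. One round is described by
\begin{equation}\label{recursion}
\begin{aligned}
b_{j-1}+s_j&=p\,(b_{j+1}+s_j)+p's_{j+1},\\
s_{j-1}&=k\,(b_{j+1}+s_j)+k's_{j+1}.
\end{aligned}
\end{equation}
Here we may take any integers $0<p<k$, $k'>0$ and $p'$ with $pk'-p'k=1$. We call $(p,k,k')=(p_j,k_j,k_j')$ the $j$th \textsf{digit}.

We start at a large index $j_0$, on which constants may depend, and write $x=x^{(j_0)}=Q_jx^{(j)}$. The matrix $\Omega$ is invertible and the reversal changes its sign, so $Q_j^{\mathsf T}\Omega Q_j=\pm\Omega$. Hence
\begin{equation}\label{symplectic}
\|Q_j^{-1}\|\lesssim\|Q_j\|
\end{equation}
for any choice of digits.

\emph{Step 2: random digits.}
Let
\[
\delta_j=\frac1{j\lambda_j^2\log j},\qquad K_j=2j\lambda_j,
\]
and take $j_0$ large enough that $\sum_{j\geq j_0}(2\delta_j+e^{-K_j})\leq1/10$. Set
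\[
H_{j_0-1}=1,\quad H_{j_0}=e^{K_{j_0}},\quad H_{j+1}=k_j'H_{j-1},\quad N_j=\delta_jH_j/H_{j-1}.
\]
Given the earlier digits, choose the $j$th by three uniform choices:
\begin{itemize}
\item a reduced fraction $p/k\in(0,1)$ with $N_j\leq k\leq2N_j$;
\item an integer $l\in[K_j,K_j+j]$;
\item an integer $k'$ such that $pk'\equiv1\pmod k$, $e^l\leq k'/k<e^{l+1}$, and $\lfloor k'/k\rfloor$ is even.
\end{itemize}
Then $H_{j+1}/H_j\asymp\delta_jk_j'/k_j=e^{K_j+O(j)}$. For large $j_0$ the $H_j$ increase and all the $N_j$ are large. Uniformly in the digits,
\begin{equation}\label{Hgrowth}
\log H_j\sim j^2\lambda_j .
\end{equation}
Each possible $j$th digit has conditional probability
\[
\lesssim\frac{k}{jN_j^2k'}\asymp\frac{H_{j-1}^2}{j\delta_jH_jH_{j+1}} .
\]
The product of these bounds telescopes. Prescribing all digits before the $j$th, together with $p_j/k_j$, therefore has probability at most
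\begin{equation}\label{prefix}
C^j\Big(\prod_{j_0\leq i<j}\frac1{i\delta_i}\Big)\frac1{H_{j-1}^2H_j}\cdot\frac1{N_j^2}\leq e^{(1+o(1))j\lambda_j}H_j^{-3}.
\end{equation}

\emph{Step 3: non-unique ergodicity.}
Let $x\in Q_J\R^4_{\geq0}$, put $m_j=H_js_j$, and let $\bar m=\max(m_{j_0-1},m_{j_0})$. By \eqref{recursion},
\[
0\leq m_{j-1}-m_{j+1}\leq2\delta_jm_j+e^{-K_j}m_{j+1}\qquad(j_0\leq j<J).
\]
So each $m_j$ with $j\leq J$ differs by at most $\bar m/10$ from the initial term of the same parity. In particular
\begin{equation}\label{norm}
|x|\lesssim H_{J-1}s_{J-1}+H_Js_J,\qquad\text{and hence}\qquad\|Q_J\|\lesssim H_J .
\end{equation}

Take $x^{(J)}=(1,0,0,0)$, normalize $x$, and pass to limits along even and along odd $J$. The convex cone $\bigcap_JQ_J\R^4_{\geq0}$ thus contains nonzero points with $m_{j_0}\leq m_{j_0-1}/10$ and with $m_{j_0-1}\leq m_{j_0}/10$. So for each digit sequence $\omega$ and each $t\in[1,2]$, we can choose a point $x(\omega,t)$ of this cone with $|x|=1$ and $m_{j_0}=t\,m_{j_0-1}$. It satisfies
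\[
s_j\asymp1/H_j\quad\text{for all }j .
\]
By \eqref{recursion} all the vectors $x^{(j)}$ are positive, so $x(\omega,t)$ follows the Rauzy path prescribed by $\omega$. Different values of $t$ give different points. Hence all these points belong to $\NUE(\pi)$.

\emph{Step 4: nearby points have nearby digits.}
Let $x=x(\omega,t)$ and $\tilde x=x(\tilde\omega,\tilde t)$ be at distance at most $\rho$. Then $|t-\tilde t|\lesssim\rho$. Suppose that their digits agree before the $i$th. We claim that
\begin{align}
|p_i/k_i-\tilde p_i/\tilde k_i|&\lesssim\rho H_{i-1}^2,\label{sepone}\\
|k_i/k_i'-k_i/\tilde k_i'|&\lesssim\rho H_i^2\qquad\text{if }p_i/k_i=\tilde p_i/\tilde k_i .\label{septwo}
\end{align}

By \eqref{symplectic} and \eqref{norm}, $\|x^{(i)}-\tilde x^{(i)}\|\lesssim\rho H_i$. From \eqref{recursion},
\begin{equation}\label{snext}
s_{i+1}=p_is_{i-1}-k_i(b_{i-1}+s_i),
\end{equation}
and this expression does not involve $k_i'$. So $s_{i+1}$ is the sum of the first two coordinates of $Q^{-1}x$, where $Q$ is the matrix $Q_{i+1}$ with $k_i'$ replaced by its least positive residue modulo $k_i$. By \eqref{norm}, $\|Q\|\lesssim k_iH_{i-1}+H_i\lesssim H_i$. Therefore
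\begin{equation}\label{slip}
|s_{i+1}-\tilde s_{i+1}|\lesssim\rho H_i\qquad\text{if }p_i/k_i=\tilde p_i/\tilde k_i .
\end{equation}

Apply these estimates at index $i-1$; when $i=j_0$ the resulting bounds are trivial. They show that $\alpha=(b_{i-1}+s_i)/s_{i-1}\in[0,1]$ satisfies $|\alpha-\tilde\alpha|\lesssim\rho H_{i-1}^2$. By \eqref{snext} and $s_{i-1}\geq k_i's_{i+1}$,
\[
0\leq p_i/k_i-\alpha\leq1/(k_ik_i')\leq e^{-K_i}N_i^{-2}.
\]
Distinct admissible fractions differ by at least $1/(4N_i^2)$, so \eqref{sepone} follows.

For \eqref{septwo}, consider
\[
\zeta=\frac{k_is_{i+1}}{s_{i-1}-k_is_i}=\frac1{k_i'/k_i+b_{i+1}/s_{i+1}}\leq1 .
\]
The first denominator is at least $k_i's_{i+1}\asymp1/H_{i-1}$. So \eqref{slip} gives $|\zeta-\tilde\zeta|\lesssim\rho k_iH_iH_{i-1}\lesssim\rho H_i^2$. Now $b_{i+1}/s_{i+1}\in[0,1]$, while distinct admissible values of $k_i'/k_i$ differ by at least $2$. This proves \eqref{septwo}.

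In particular, a first disagreement in $p_i/k_i$ forces $\rho\gtrsim(N_iH_{i-1})^{-2}\geq H_i^{-2}$. A first disagreement in $k_i'$ forces $\rho\gtrsim(k_i/k_i')^2H_i^{-2}\asymp\delta_i^2H_{i+1}^{-2}$.

\emph{Step 5: mass distribution.}
Let $U$ have small diameter $\rho>0$. We bound the outer probability that $x(\omega,t)\in U$ for some $t$. Fix one such $\omega$, and let $j$ be the largest index with $\rho\leq j^{-5}H_j^{-2}$. By Step 4, every other such sequence has the same digits before the $j$th, and the same fraction $p_j/k_j$.

Put $y=\rho H_j^2$. The maximality of $j$ gives $y\geq e^{-2K_j-O(j)}$. By \eqref{septwo}, there are at most $e^{O(j)}ye^{2K_j}$ possible values of $k_j'$, each of conditional probability $O(e^{-K_j})$. Their total conditional probability is thus at most
\[
\min\big(1,e^{O(j)}ye^{K_j}\big)\leq e^{O(j)}y^{1/2}e^{K_j/2}.
\]
For each of these values, \eqref{sepone} confines $p_{j+1}/k_{j+1}$ to an interval of length $O(y)$. This has conditional probability $\lesssim y+N_{j+1}^{-2}\leq e^{O(j)}y$.

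Combine these bounds with \eqref{prefix}, and recall that $t$ is confined to an interval of length $O(\rho)$. Taking $t$ uniform in $[1,2]$, we see that $\{(\omega,t):x(\omega,t)\in U\}$ has outer probability at most
\[
\rho\,H_j^{-3}y^{3/2}e^{(1+o(1))j\lambda_j+K_j/2}=\rho^{5/2}e^{(2+o(1))j\lambda_j}.
\]
By \eqref{Hgrowth}, $\log(1/\rho)\sim2j^2\lambda_j$, and so $\log\Psi(\rho)\sim\sqrt2\,j\lambda_j$. The last bound therefore equals $\rho^{5/2}\Psi(\rho)^{\sqrt2+o(1)}$.

Fix $\kappa'\in(\sqrt2,\kappa)$. Summing over any sufficiently fine cover of $\NUE(\pi)$ gives $\HH^{\psi_{\kappa'}}(\NUE(\pi))\geq1$. Since $\psi_\kappa(r)/\psi_{\kappa'}(r)\to\infty$ as $r\to0$, we conclude that $\HH^{\psi_\kappa}(\NUE(\pi))=\infty$.
\end{proof}

\end{document}
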